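# The complexity of multistage stochastic linear programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of multistage stochastic linear programming in the standard model, where decisions are continuous and do not affect the noise. The exact problem is EXP-complete, even in fixed dimension with one fair coin per stage. So is quantified linear programming. With relatively complete recourse, approximation is PSPACE-complete, even at constant accuracy. When the distribution is available only through conditional sampling, the number of samples needed in dimension $d$ with $T$ random stages is $d^T$, up to logarithmic factors, for each fixed $T$.

## 1. Introduction

Consider the program

$$
v^*=\min\ \mathbb E\sum_{t=0}^T c_t^\top x_t
\quad\text{s.t.}\quad W_0x_0\le h_0,\qquad W_tx_t+B_tx_{t-1}\le h_t(\xi_t)\quad(1\le t\le T). \tag{1}
$$

The decision $x_t\in[0,1]^{d_t}$ is a function of $\xi_1,\dots,\xi_t$. The *dimension* is $\max_t d_t$. The noise has finite support unless stated otherwise, and its law does not depend on the decisions.

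Let $V_t(x_{t-1},\xi_1,\dots,\xi_t)$ be the optimal conditional expected cost of stages $t,\dots,T$. A feasible $x_0$ is *$\varepsilon$-optimal* if $c_0^\top x_0+\mathbb E V_1(x_0,\xi_1)\le v^*+\varepsilon$. We use the following terms.

- An instance is *explicit* if the $\xi_t$ are independent and all data, supports and probabilities are listed stage by stage as rationals. It is a *coin instance* if, moreover, each $\xi_t$ is a fair bit.
- It has *relatively complete recourse* (RCR) if stage 0 is feasible and every feasible partial trajectory can be extended for every next outcome.
- It is *regular* if it has RCR and, on the reachable states, each $V_t$ takes values in $[0,1]$ and is 1-Lipschitz in $x_{t-1}$ for the $\ell_1$ norm.

### Previous results

Dyer and Stougie [5] proved that two-stage stochastic programming is #P-hard. Hanasusanto, Kuhn and Wiesemann [8] corrected the proof for uniform distributions and extended it to high-accuracy approximation. Buchheim [2] proved strong #P-hardness with fixed recourse, and #P-hardness with a single uniform random variable.

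For many stages, Dyer and Stougie proved PSPACE-hardness in a nonstandard model in which decisions change the later distributions. The standard model was left open. Other PSPACE-hardness results use discrete decisions [7, 11].

Shapiro and Nemirovski [19] argued that two-stage problems can be solved to reasonable accuracy by sampling, while multistage problems are in general intractable. Their evidence was that the sample size *upper* bounds grow exponentially with $T$; see also [18]. Lower bounds are known for particular methods: sample average approximation (SAA) [13] and dual dynamic programming [24]. They are also known for planning in Markov decision processes [23], which are not convex programs of small dimension. In fixed dimension, stochastic dual dynamic programming has iteration complexity polynomial in $T$ and $1/\varepsilon$ under Lipschitz assumptions [9].

The worst-case analogue of (1) is *quantified linear programming* (QLP) [22]. Here one decides a system of weak linear inequalities under a quantifier prefix, with universal variables ranging over bounded intervals. QLP is coNP-hard, and two-stage robust linear programming is coNP-complete [12]. PSPACE-hardness was known for the richer language of quantified linear implications [6].

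To my knowledge, nothing beyond #P-hardness was known for (1), nothing beyond coNP-hardness for QLP, and no hardness result for regular instances at constant accuracy.

### New results

**Theorem 1.** Deciding whether $v^*\le0$ for explicit instances is EXP-complete. Hardness holds for coin instances of one fixed dimension, in which only $T$ and the stage-0 constraints depend on the input, under either of these restrictions:

(a) the instance is feasible and $v^*\in\{0,1\}$;

(b) the instance has RCR.

In both cases, unconditionally, no deterministic algorithm runs in time $2^{o(T)}\operatorname{poly}(\text{input size})$.

For coin instances the deterministic equivalent linear program is solvable in time $2^{O(T)}\operatorname{poly}(\text{input size})$. That method is therefore optimal up to the constant in the exponent.

**Corollary 2.** QLP is EXP-complete. The hardness in Theorem 1(a) also holds when the $\xi_t$ are independent and uniform on $[0,1]$.

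By (a), even coarse approximation is EXP-hard without RCR. With RCR the complexity drops to PSPACE.

**Theorem 3.**

(a) Given an explicit instance with RCR and $\varepsilon>0$ in binary, $v^*$ can be computed within $\varepsilon$ in polynomial space.

(b) For every fixed $\delta\in(0,1)$, it is PSPACE-hard to distinguish $v^*=0$ from $v^*\ge1-\delta$ for regular coin instances with all coefficients and right-hand sides in $\{0,\pm1\}$. Finding a $1/5$-optimal $x_0$ is PSPACE-hard on the same class.

Thus regular explicit instances admit a polynomial-time algorithm computing $v^*$ within $1/3$ if and only if P = PSPACE. Corollary 8 extends the hardness to strongly monotone multistage complementarity problems.

For the last result, the algorithm knows $c_t,W_t,B_t,h_t(\cdot)$ but not the law of the noise, which may be dependent across stages. An *oracle call* supplies a history and receives a conditional sample of the rest of the path. Computation is free. Let $N(d,T)$ be the least number of calls with which a randomized algorithm finds a $1/2$-optimal $x_0$ with probability at least $2/3$ on every regular instance of dimension at most $d$.

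**Theorem 4.** There is an absolute constant $C$ such that, for $T\ge1$ and $d\ge2^{19}T^3$,

$$
\Big(\frac{d}{2^{19}T^3}\Big)^T\le N(d,T)\le\big(C\,dT^2\log d\big)^T .
$$

The upper bound is the standard SAA estimate. The lower bound is new and applies to all algorithms.

### Method

Chen, Shapiro and Sun [4] analyse two-stage problems by eliminating the recourse. They replace a strongly monotone recourse complementarity problem by its Lipschitz solution map. When RCR fails, the elimination also leaves an induced constraint: the intersection, over scenarios, of the sets on which recourse exists. They use these objects to prove that SAA converges.

Our proofs also eliminate stages, by backward induction, and we design what this leaves behind. In Section 2, the solution map of a complementarity problem advances a computation by one step. Intersecting the induced constraints of two scenarios then doubles the number of steps. In Sections 3 and 4, elimination preserves the Lipschitz constant, and each elimination step decodes an error-correcting code. The ingredients are credited where they are used.

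## 2. The exact problem

For a matrix $A$, the strongly monotone complementarity problem

$$
0\le u'\ \perp\ u'-Au\ge0 \tag{2}
$$

has the unique solution $u'=(Au)_+$, the coordinatewise positive part.

### 2.1 Iterating the solution map

The first lemma is a version of the simulation of Siegelmann and Sontag [21]. For a related EXP-completeness result about iterated Bellman operators, see [1].

**Lemma 5.** Let $L\in\mathrm{TIME}(2^{O(n)})$. There is a fixed matrix $A\in\mathbb Q^{p\times p}$ with the following property. From $w\in\{0,1\}^n$ one can compute in polynomial time a vector $a$ and an integer $T=O(n)$ such that the orbit

$$
\hat u_0=a,\qquad \hat u_i=(A\hat u_{i-1})_+
$$

stays in $[0,1]^p$, and the first coordinate of $\hat u_{2^T}$ is $0$ if $w\in L$ and $1/4$ otherwise.

*Proof.* The language $L$ is decided within $2^{cn+c}$ steps, for some integer $c$, by a finite-state machine with two binary stacks. A step depends on the *case* $\kappa=(q,\alpha_1,\alpha_2)$, where $q$ is the state and $\alpha_j\in\{0,1,\bot\}$ is the top of stack $j$, with $\bot$ meaning empty. The step changes the state and pushes, pops or keeps each stack. An empty stack is never popped, and halting configurations do not change.

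Encode a stack $\beta_1\beta_2\cdots$, top first, as $s=\sum_i(2\beta_i+1)4^{-i}$. Then $s=0$ if the stack is empty, $4s\in[1,2)$ if its top is 0, and $4s\in[3,4)$ if its top is 1.

We use four blocks of coordinates. Each block is the positive part of a linear function of the cyclically preceding block.

*Block 0* holds a constant $o=1$, the state indicators $e_q$, and the stack codes $s_1,s_2$.

*Block 1* holds a copy of block 0 and $b_{j,i}=(4s_j-io)_+$ for $i=0,1,2,3$. The indicators of the top symbols are linear in this block:

$$
\tau_{j,1}=b_{j,2}-b_{j,3},\qquad \tau_{j,0}=b_{j,0}-b_{j,1}-\tau_{j,1},\qquad \tau_{j,\bot}=o-b_{j,0}+b_{j,1}.
$$

*Block 2* holds $o,s_1,s_2$ and the case indicators $\pi_\kappa=(e_q+\tau_{1,\alpha_1}+\tau_{2,\alpha_2}-2o)_+$.

*Block 3* holds $o$, the $\pi_\kappa$, and $s_{j,\kappa}=(\mathrm{op}_{j,\kappa}-3(o-\pi_\kappa))_+$. Here $\mathrm{op}_{j,\kappa}$ is

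$$
s_j,\qquad (s_j+(2\beta+1)o)/4,\qquad\text{or}\qquad 4s_j-(2\beta+1)o,
$$

according as case $\kappa$ keeps stack $j$, pushes $\beta$, or pops $\beta$. All three are at most 3. So $s_{j,\kappa}$ is the new stack code in the active case and is zero in all other cases.

The next block 0 copies $o$, sets $s_j=\sum_\kappa s_{j,\kappa}$, and sets $e_q$ to the sum of $\pi_\kappa$ over the cases leading to $q$.

Let $A$ be the resulting block-cyclic matrix. Start with the initial configuration in block 0 and zeros elsewhere. At time $i$ only block $i\bmod4$ is nonzero, all entries lie in $[0,4]$, and four iterations perform one machine step. The iteration is positively homogeneous, so let $a$ be one quarter of this starting vector. Take $T=cn+c+2$, and list the block-0 indicator of the rejecting state first. ∎

### 2.2 Replacing complementarity by linear constraints

The graph of (2) is not convex. However, an entire orbit is the unique solution of a discounted linear program. We write its primal constraints, dual constraints and duality gap as a single polyhedral relation between consecutive states.

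Fix a rational $\gamma\in(0,\frac12]$ with $\gamma\sum_{j,k}|A_{jk}|\le\frac14$. Write points of $Z=[0,1]^{2p+1}$ as $z=(u,y,g)$, with $u,y\in[0,1]^p$. Define a polytope $R\subset Z\times Z$ by letting $(z,z')\in R$ if

$$
u'\ge Au,\qquad y\le\tfrac12\mathbf 1+\gamma A^\top y',\qquad g=\tfrac1{2p}\mathbf 1^\top u'+\gamma g'.
$$

An *$N$-chain* is a sequence $z_0,\dots,z_N$ with $(z_{i-1},z_i)\in R$ for all $i$. For the constant vector $a$, consider the linear boundary conditions

$$
u_0=a,\qquad y_N=0,\qquad g_N=0,\qquad p\,g_0\le y_0^\top Aa. \tag{3}
$$

**Lemma 6.** For every $N\ge1$ there is an $N$-chain satisfying (3). Every such chain has $u_i=\hat u_i$ for all $i$.

*Proof.* Put $\bar y_i=\frac12\mathbf 1+\gamma A^\top y_i$. If $y_i\in[0,1]^p$, then $\bar y_i\in[\frac14,\frac34]^p$. For a chain satisfying the three equations in (3), telescoping gives

$$
\begin{aligned}
&\sum_{i=1}^N\gamma^{i-1}\Big[y_{i-1}^\top(u_i-Au_{i-1})+(\bar y_i-y_{i-1})^\top u_i\Big]\\
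&\quad=\sum_{i=1}^N\gamma^{i-1}\Big[\tfrac12\mathbf 1^\top u_i+\gamma y_i^\top Au_i-y_{i-1}^\top Au_{i-1}\Big]
=p\,g_0-y_0^\top Aa .
\end{aligned} \tag{4}
$$

Every coordinatewise product in the first line is nonnegative, so the inequality in (3) forces all of them to vanish. In each coordinate, at least one of $y_{i-1}$ and $\bar y_i-y_{i-1}$ is positive. Hence $0\le u_i\perp u_i-Au_{i-1}\ge0$, and $u_i=\hat u_i$ by induction.

For existence, take $u_i=\hat u_i$, $y_N=0$ and $g_N=0$, and work backwards. Set $y_{i-1,j}=\bar y_{i,j}$ if $u_{i,j}>0$, and $y_{i-1,j}=0$ otherwise. Define $g_{i-1}$ by its equation; it lies in $[0,1]$ because $\gamma\le\frac12$. This is a chain for which all the products in the first line of (4) vanish. So (3) holds. ∎

### 2.3 Proof of Theorem 1

The deterministic equivalent of an explicit instance is a linear program of exponential size. This proves membership in EXP.

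For hardness, fix an EXP-hard language $L\in\mathrm{TIME}(2^{O(n)})\setminus\mathrm{TIME}(2^n)$. One can take the disjoint union of a padded EXP-complete language and a language given by the time hierarchy theorem. Apply Lemma 5 and put $N=2^T$. We check an $N$-chain by the recursive halving of Savitch [14].

The decisions are $x_t=(l_t,m_t,r_t)\in Z^3$. At stage 0, impose (3) on $(z_0,z_N)=(l_0,r_0)$. The cost is four times the first coordinate of $r_0$. At stages $1,\dots,T$, impose the linear constraints

$$
\|(l_t,r_t)-(l_{t-1},m_{t-1})\|_\infty\le\xi_t,\qquad
\|(l_t,r_t)-(m_{t-1},r_{t-1})\|_\infty\le1-\xi_t. \tag{5}
$$

At stage $T$, also impose $(l_T,r_T)\in R$.

Now eliminate the stages backwards. The induced constraint sets are $K_T=\{(l,m,r)\in Z^3:(l,r)\in R\}$ and

$$
K_{t-1}=\bigcap_{\xi_t\in\{0,1\}}\{x_{t-1}\in Z^3:\text{some }x_t\in K_t\text{ satisfies (5)}\}.
$$

A decision $x_t$ can be continued in every scenario exactly when $x_t\in K_t$. Let $\Pi_t$ be the projection of $K_t$ onto $(l,r)$. For each value of the coin, one constraint in (5) is an equation and the other is vacuous. Therefore

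$$
K_{t-1}=\{(l,m,r):(l,m)\in\Pi_t,\ (m,r)\in\Pi_t\},\qquad \Pi_{t-1}=\Pi_t\circ\Pi_t .
$$

Since $\Pi_T=R$, the set $\Pi_0$ consists of the endpoint pairs of $N$-chains. By Lemma 6 the program is feasible, and in every feasible policy the $u$-part of $r_0$ is $\hat u_N$. So $v^*=0$ if $w\in L$, and $v^*=1$ otherwise. This proves (a).

For (b), write $R=\{\zeta\in Z^2:G\zeta\le b\}$. Replace the last constraint by $G(l_T,r_T)\le b+M\sigma\mathbf 1$, with a new variable $\sigma\in[0,1]$ of unit cost. Choose the constant $M$ so that $\sigma=1$ is always feasible. Constraints (5) can always be satisfied, so RCR holds. Costs are nonnegative and the minimum is attained. Hence $v^*=0$ exactly when the program in (a) has a feasible policy of cost zero, that is, when $w\in L$.

Finally, $T=O(n)$. An algorithm with running time $2^{o(T)}\operatorname{poly}(\text{input size})$ would decide $L$ in time $2^{o(n)}$, contrary to the choice of $L$. ∎

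### 2.4 Proof of Corollary 2

Rescale the universal variables of a QLP to $[0,1]$. Suppose a nonanticipative strategy $x(\cdot)$ satisfies the system for all $\xi\in\{0,1\}^T$. For $\xi\in[0,1]^T$, let $\beta_1,\dots,\beta_T$ be independent bits with $\mathbb E\beta_t=\xi_t$, and play $\mathbb E\,x_t(\beta_1,\dots,\beta_t)$. This strategy is nonanticipative and satisfies the system by linearity.

So universal quantification over $[0,1]$ is equivalent to quantification over $\{0,1\}$. Thus QLP reduces to a linear program of exponential size and lies in EXP. It is EXP-hard by construction (a) with the added constraint that the cost is zero.

With uniform noise, the same interpolation gives a feasible policy. Conversely, consider any almost surely feasible policy. Then $x_T\in K_T$ almost surely. Suppose $x_t\in K_t$ almost surely. For almost every history, the set of $\xi_t$ for which $x_{t-1}$ has a successor in $K_t$ has full measure. This set is closed because $K_t$ is compact, so it contains 0 and 1. Hence $x_{t-1}\in K_{t-1}$ almost surely. By induction $x_0\in K_0$, and the optimal value is unchanged. ∎

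## 3. Approximation with relatively complete recourse

### 3.1 Proof of Theorem 3(a)

We use Hoffman's bound in the following form [15, Theorem 10.5]. For a rational matrix $W$ there is $H\le2^{\operatorname{poly}(\operatorname{size}W)}$ such that

$$
\operatorname{dist}_\infty(x,\{y:Wy\le b\})\le H\|(Wx-b)_+\|_\infty
$$

for all $x$ and all $b$ for which the polyhedron is nonempty.

Choose $H\ge1$ of polynomial bit length that works for all $W_t$, with the box constraints included. Let it also bound all $\|W_t\|_\infty+\|B_t\|_\infty$ and $\|c_t\|_1$. For $\eta$ a negative power of two, let $v_\eta$ be the optimum over policies that take values in the $\eta$-grid of the cube and violate each constraint by at most $H\eta$. Rounding an optimal policy gives

$$
v_\eta\le v^*+(T+1)H\eta .
$$

Conversely, repair a grid policy stage by stage. Replace $x_t$ by a nearest point that is feasible given the repaired $x_{t-1}$; such a point exists by RCR. The distances moved satisfy $e_t\le H(H\eta+He_{t-1})$, with $e_{-1}=0$. Hence $e_t\le(2H^2)^{t+1}\eta$, and

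$$
v^*\le v_\eta+(T+1)H(2H^2)^{T+1}\eta .
$$

Thus some $\eta$ of polynomial bit length gives $|v_\eta-v^*|\le\varepsilon$. Compute $v_\eta$ by depth-first dynamic programming over grid points and outcomes. The recursion has depth $O(T)$, and all finite values in it have a common denominator of polynomial bit length. So polynomial space suffices. ∎

### 3.2 Guarded networks

To prove hardness, we first give a class of discrete games whose linear relaxation is exact and regular.

A *guarded network* has disjoint vertex sets $U_0=\{\mathrm{src}\},U_1,\dots,U_{T+1}$. Its *layer* $t$ is a set $E_t$ of arcs from $U_t$ to $U_{t+1}$. Parallel arcs are allowed, and $E_T=\{e^*\}$. Each arc in $E_t$ has a *guard*, which prescribes the values of some of the coins $\xi_1,\dots,\xi_t$. The arc is *open* if its guard holds.

A traveller starts at src. In layer $t$ she sees $\xi_1,\dots,\xi_t$ and must take an open arc. She wins if she crosses $e^*$. Her optimal conditional winning probabilities are $p(v)=1$ on $U_{T+1}$ and, for $v\in U_t$,

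$$
\bar p(v)=\max\{p(\operatorname{head}e):e\text{ is open and leaves }v\},\qquad
p(v)=\mathbb E[\bar p(v)\mid\xi_1,\dots,\xi_{t-1}],
$$

where $\max\emptyset=0$.

Let $\ell_{t,e}\in\{1,\xi_t,1-\xi_t\}$ indicate that coin $t$ does not contradict the guard of $e$, with $\ell_{0,e}=1$. The *flow program* has stage-$t$ variables $f_t=(f_e)_{e\in E_t}$ and $z_t=(z_{t,e})_e$, the latter indexed by all arcs. Its stage-$t$ constraints are

$$
z_{t,e}\le\ell_{t,e},\qquad z_{t,e}\le z_{t-1,e}\ \ (t\ge1),\qquad
f_e\le z_{t,e}\ \ (e\in E_t),\qquad \operatorname{out}(v)\le\operatorname{in}(v)\ \ (v\in U_t). \tag{6}
$$

Here in and out are total inflow and outflow, with $\operatorname{in}(\mathrm{src})=1$. The cost is $1-f_{e^*}$. To match (1), minimize a last-stage variable bounded below by this quantity. All data lie in $\{0,\pm1\}$.

**Lemma 7.** The flow program is regular and has value $1-p(\mathrm{src})$. Moreover, let $(f,z)$ be any nonnegative nonanticipative process, and let $\Delta$ be the sum of its violations of (6), excluding the flow constraint at src. Then

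$$
\mathbb E f_{e^*}\le\sum_{e\in E_0}f_e\,p(\operatorname{head}e)+\mathbb E\Delta. \tag{7}
$$

*Proof.* Put $\Phi_t=\sum_{e\in E_t}f_e\,p(\operatorname{head}e)$. For $t\ge1$, let $\Delta_t$ sum the violations of all constraints indexed by an arc in $E_t$ or a vertex in $U_t$.

If $e\in E_t$ is closed, then $\ell_{s,e}=0$ for some $s\le t$. The constraints $f_e\le z_{t,e}\le\dots\le z_{s,e}\le0$ show that $f_e$ is at most the total violation indexed by $e$. For the open arcs, use the flow constraints and $0\le\bar p\le1$. This gives

$$
\Phi_t\le\sum_{v\in U_t}\operatorname{in}(v)\,\bar p(v)+\Delta_t .
$$

Since $\operatorname{in}(v)$ depends only on $\xi_1,\dots,\xi_{t-1}$, we get $\mathbb E\Phi_t\le\mathbb E\Phi_{t-1}+\mathbb E\Delta_t$. Summing proves (7), and hence $v^*\ge1-p(\mathrm{src})$. Equality is attained by sending unit flow along an optimal traveller's path, with $z_{t,e}=\min_{s\le t}\ell_{s,e}$.

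Zero is always a feasible decision. So RCR holds and $V_t\in[0,1]$.

For the Lipschitz bound, take two stage-$t$ states $(f_t,z_t)$ and $(f'_t,z'_t)$, and a feasible continuation of the first. For $i>t$ and $e\in E_i$ with tail $v$, define successively

$$
z'_i=\min(z_i,z'_t),\qquad
\theta_v=\min\Big(1,\frac{\operatorname{in}'(v)}{\operatorname{in}(v)}\Big),\qquad
f'_e=\min(z'_{i,e},\theta_vf_e),
$$

with $\theta_v=1$ if $\operatorname{in}(v)=0$. This is a feasible nonanticipative continuation of the second state. We have

$$
0\le f_e-f'_e\le(1-\theta_v)f_e+|z_{t,e}-z'_{t,e}|,\qquad
(1-\theta_v)\operatorname{out}(v)\le|\operatorname{in}(v)-\operatorname{in}'(v)|.
$$

Hence $\|f_i-f'_i\|_1\le\|f_{i-1}-f'_{i-1}\|_1+\sum_{e\in E_i}|z_{t,e}-z'_{t,e}|$. Summing over $i$ shows that, in every scenario, the cost increases by at most the $\ell_1$ distance between the two states. By symmetry, $V_{t+1}$ is 1-Lipschitz. ∎

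### 3.3 Proof of Theorem 3(b)

We implement the interactive proof for quantified Boolean formulas [10, 17], in Shen's form [20], as a guarded network of polynomial size. Vertices store the prover's messages, which have logarithmic length. Guards read the past coins. This is close to the "weak verifier" of [17].

**Arithmetization.** It is PSPACE-hard to decide $\mathsf Q_1X_1\cdots\mathsf Q_nX_n\,\varphi$, where $\varphi$ is a CNF with at most three literals per clause. We may assume that each variable occurs at most five times. To arrange this, give each occurrence its own innermost existential copy, and link the variable and its copies in a path of two-clause equivalences.

Put $J=n(n+1)$. Let $\mathbb F$ be the field of size $q=2^k$, where $q$ is the least power of two with $q\ge5J/\delta$. Represent literals by $X_i$ or $1-X_i$, and a clause by $C=1-\prod(1-\text{literal})$. Let $P$ be the product of the clause polynomials.

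For a polynomial $G$, let $G^0,G^1$ be its restrictions to $X_i=0,1$, and define

$$
\forall_iG=G^0G^1,\qquad \exists_iG=1-(1-G^0)(1-G^1),\qquad L_iG=(1-X_i)G^0+X_iG^1 .
$$

Let $O_1,\dots,O_J$ be the list

$$
\mathsf Q_1,L_1,\dots,L_n,\ \ \mathsf Q_2,L_1,\dots,L_n,\ \ \dots,\ \ \mathsf Q_n,L_1,\dots,L_n,
$$

and let $i(j)$ be the index of the variable on which $O_j$ acts. Put $P_J=P$ and $P_{j-1}=O_jP_j$.

The $L_i$ do not increase individual degrees, and quantifiers are applied only to multilinear polynomials. So every $P_j$ has degree at most 5 in each variable. The $L_i$ preserve values on $\{0,1\}^n$. So $P_0$ is the constant 1 if the formula is true, and 0 otherwise.

Let $r_1,\dots,r_J$ be independent and uniform in $\mathbb F$. Put $a^0=0\in\mathbb F^n$, and obtain $a^j$ from $a^{j-1}$ by replacing coordinate $i(j)$ with $r_j$. Let $g_j^*$ be the univariate polynomial obtained from $P_j$ by fixing all other coordinates as in $a^{j-1}$. Applying $O_j$ to univariate polynomials by the same formulas, we have

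$$
(O_jg_j^*)\big(a^{j-1}_{i(j)}\big)=P_{j-1}(a^{j-1}),\qquad g_j^*(r_j)=P_j(a^j). \tag{8}
$$

**The network.** There are $J$ rounds of $k+1$ layers each. The coins of the last $k$ layers of round $j$ encode $r_j$. Between rounds, the vertices are *claims* $v\in\mathbb F$. The source is the claim 1. Round $j$ consists of the following layers.

1. For every polynomial $g$ of degree at most 5 and every $\alpha\in\mathbb F$, an arc leads from the claim $(O_jg)(\alpha)$, if that claim is present, to a vertex $g$. Its guard is $a^{j-1}_{i(j)}=\alpha$.
2. The next $k-1$ layers copy the vertex $g$, without guards.
3. For every $g$ and $\rho\in\mathbb F$, an arc leads from $g$ to the claim $g(\rho)$. Its guard is $r_j=\rho$.

The coordinate tested in item 1 is either a specified earlier $r_{j'}$, so that the guard prescribes past coins, or the constant 0. In the latter case use only $\alpha=0$, with no guard.

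After round $J$, the network checks that the final claim $v$ equals $P(a^J)$. Use vertices $(v,w)\in\mathbb F^2$, identifying the claim $v$ with $(v,1)$. For each clause $C$ add one layer, with an arc $(v,w)\to(v,wC(\alpha))$ for each assignment $\alpha$ of field elements to the variables of $C$. Its guard says that $a^J$ agrees with $\alpha$. Finally, join the vertices $(v,v)$ to the tail of an unguarded arc $e^*$.

There are polynomially many layers, each with at most $q^7$ arcs. So the construction takes polynomial time.

**The gap.** If the formula is true, the traveller chooses $g_j^*$ in every round and always wins, by (8).

Suppose it is false. Call a claim after round $j$ *correct* if it equals $P_j(a^j)$. The initial claim is incorrect, and winning requires a correct final claim. If the claim entering round $j$ is incorrect, (8) forces $g\ne g_j^*$. Both polynomials are determined before any coin of $r_j$ is seen. They therefore agree at $r_j$ with conditional probability at most $5/q$. Hence $p(\mathrm{src})\le5J/q\le\delta$, and Lemma 7 gives the stated gap.

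**First-stage decisions.** Take $\delta=1/10$, and let $p_0$ be the winning probability of the network above. Shift all layers and coins by one, and add a new source with two arcs $e_1,e_2$. Arc $e_1$ leads to the old source. Arc $e_2$ starts a separate path to the tail of $e^*$, whose only guard is $\xi_1=1$, on its second arc. Now $v^*=1-\max(p_0,\frac12)$.

For a nonnegative nonanticipative process, let $\Delta'=\Delta+(f_{e_1}+f_{e_2}-1)_+$ be its total violation of (6). By (7),

$$
\mathbb E[1-f_{e^*}+\Delta']\ \ge\ \tfrac12+f_{e_1}\big(\tfrac12-p_0\big).
$$

Consequently,

$$
\mathbb E[1-f_{e^*}+\Delta']\le v^*+\tfrac15
\quad\Longrightarrow\quad
\begin{cases}f_{e_1}\ge3/5&\text{if the formula is true},\\ f_{e_1}\le1/2&\text{if it is false}.\end{cases} \tag{9}
$$

In particular, a $1/5$-optimal first-stage decision decides the formula. ∎

### 3.4 Strongly monotone problems

In [4], strong monotonicity yields exponentially fast convergence of SAA for two stages. The next result shows that it does not make the multistage problem tractable.

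**Corollary 8.** Consider the problem of finding a nonanticipative $w=(w_0,\dots,w_T)$ with

$$
0\le w_t\ \perp\ \mathbb E\big[(Mw+b(\xi))_t\mid\xi_1,\dots,\xi_t\big]\ge0\qquad(0\le t\le T).
$$

Here the $\xi_t$ are independent fair bits, $b$ is affine, and $M$ is deterministic, symmetric, block tridiagonal and positive definite, with polynomially bounded condition number. Computing $w_0$ within $1/25$ in the maximum norm is PSPACE-hard.

*Proof.* Write (6) for the last network as $Gx\le h(\xi)$. Introduce slacks $\sigma$, each belonging to the stage of its row. Put $w=(x,\sigma)\in\mathbb R^\nu$ and $\rho=5\nu$. Over nonnegative nonanticipative $w$, minimize

$$
\Psi(w)=\mathbb E\Big[1-f_{e^*}+\frac\rho2\|Gx+\sigma-h(\xi)\|_2^2+\frac1{2\rho}\|w\|_2^2\Big].
$$

The optimality conditions have the stated form, with $M=\rho[G\ I]^\top[G\ I]+\rho^{-1}I$. Its condition number is at most $1+\rho^2\nu^2$.

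The optimal traveller's policy has all variables and slacks in $[0,1]$, so $\min\Psi\le v^*+\frac1{10}$. Also $\Delta'\le\|Gx+\sigma-h(\xi)\|_1$, and $|r|\le\frac\rho2r^2+\frac1{2\rho}$ for all real $r$. Hence $\mathbb E[1-f_{e^*}+\Delta']\le\Psi(w)+\frac1{10}$. So (9) applies to the unique minimizer, and its coordinate $f_{e_1}$, known within $1/25$, decides the formula. ∎

## 4. Sample complexity: proof of Theorem 4

### 4.1 Upper bound

Sample a scenario tree with $N$ conditionally independent children per node, and solve the resulting program. This uses at most $2N^T$ calls.

At a node $\omega$, let $e_\omega$ be the supremum, over reachable states, of the error in the expected cost-to-go. Minimization is nonexpansive in the supremum norm. So $e_\omega$ is at most the average of the children's errors plus the uniform sampling error for the true function $V_{t+1}$, where $t$ is the depth of $\omega$.

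The reachable states have an $\ell_1$-net of radius $1/N$ and size at most $(dN)^d$. By regularity and Hoeffding's inequality, the expected uniform sampling error is $O(\sqrt{d\log(dN)/N})$. Hence

$$
\mathbb E\,e_{\rm root}=O\big(T\sqrt{d\log(dN)/N}\big).
$$

This is at most $1/12$ for some $N=O(dT^2\log d)$. The computed $x_0$ is $2e_{\rm root}$-optimal, so Markov's inequality finishes the proof.

### 4.2 Lower bound

We hide the optimal decision by recursive secret sharing [16], using a random linear code as in [3].

**The code.** Let $k=\lfloor d/(2^{19}T^3)\rfloor\ge1$ and $n=28Tk$. Let $\mathbb F$ be a field whose size $q$ is a power of two with $(84T)^2\le q<2(84T)^2$. Then $(n+1)q\le d$ and $en/k\le\sqrt q$.

Fix a nonzero $a_0\in\mathbb F^{3k}$. There are $a_1,\dots,a_n\in\mathbb F^{3k}$ such that:

- **(C1)** for each $g\ne0$, fewer than $7k$ indices $i\in[n]$ have $\langle a_i,g\rangle=0$;
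- **(C2)** $a_0$ is not in the span of any $k$ of $a_1,\dots,a_n$.

Indeed, choose the $a_i$ independently and uniformly. Then (C1) fails with probability at most $q^{3k}\binom n{7k}q^{-7k}\le q^{-k/2}$. Condition (C2) fails with probability at most $\binom nkq^kq^{-3k}\le q^{-3k/2}$. The sum is less than 1.

**The distributions.** Label the complete $n$-ary tree of depth $T$ as follows. Choose the root label $S(\emptyset)$ uniformly in $\mathbb F$. At each internal node $\omega$, independently choose $g_\omega$ uniformly subject to $\langle a_0,g_\omega\rangle=S(\omega)$. Label its children by $S(\omega i)=\langle a_i,g_\omega\rangle$.

Each fixed labelling defines a noise process. Let $r_1,\dots,r_T$ be independent and uniform in $[n]$, and put

$$
\xi_t=r_t\quad(t<T),\qquad \xi_T=\big(r_T,\,S(r_1\cdots r_T)\big).
$$

**The program.** For $g\in\mathbb F^{3k}$, define $\chi_g(i,v)=\mathbf 1[\langle a_i,g\rangle=v]$ for $0\le i\le n$ and $v\in\mathbb F$. Let $\mathcal P$ be the convex hull of the $\chi_g$. Require $x_t\in\mathcal P$ for $t<T$, and let $x_T\in[0,1]$ be the cost. For all $i\in[n]$ and $v\in\mathbb F$, impose

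$$
|x_t(0,v)-x_{t-1}(i,v)|\le\mathbf 1[\xi_t\ne i]\quad(1\le t<T),\qquad
x_T\ge\mathbf 1[\xi_T=(i,v)]-x_{T-1}(i,v).
$$

These data have the form (1) and do not depend on the labelling. The first family of constraints says that $x_t(0,\cdot)=x_{t-1}(r_t,\cdot)$. Every row of a point of $\mathcal P$ is a probability vector, and every probability vector occurs as row 0. So RCR holds.

Define $p_\omega(v)=\mathbf 1[v=S(\omega)]$ at the leaves, and at internal nodes put

$$
p_\omega(v)=\max_{g:\ \langle a_0,g\rangle=v}\ \frac1n\sum_{i=1}^np_{\omega i}(\langle a_i,g\rangle).
$$

Eliminating the stages backwards gives

$$
V_t(x_{t-1},\xi_1,\dots,\xi_t)=1-\sum_v x_{t-1}(r_t,v)\,p_{r_1\cdots r_t}(v). \tag{10}
$$

This is immediate for $t=T$. For the induction step, write $x_t=\sum_g\mu_g\chi_g$. The constraints fix the total weight of each class $\{g:\langle a_0,g\rangle=v\}$. The objective is affine in $\mu$, so it is optimal to put each class's weight on its best $g$. This proves (10), and (10) shows that the instance is regular.

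Choosing $g=g_\omega$ shows inductively that $p_\omega(S(\omega))=1$. By (C1), any other $g$ reproduces the labels of fewer than a $1/(4T)$ fraction of the children. By induction, at a node of height $\ell$ we have $p_\omega(v)\le\ell/(4T)$ for $v\ne S(\omega)$. Therefore $v^*=0$, and every $x_0\in\mathcal P$ has cost at least

$$
1-\sum_vx_0(0,v)\,p_\emptyset(v)\ \ge\ \tfrac34\big(1-x_0(0,S(\emptyset))\big).
$$

A $1/2$-optimal decision must thus satisfy

$$
x_0(0,S(\emptyset))\ge\tfrac13. \tag{11}
$$

**Claim.** Let $\omega$ have height $\ell$, and let $\Lambda$ be a set of fewer than $(k+1)^\ell$ leaves below it. Then the law of the labels on $\Lambda$, given $S(\omega)=v$, does not depend on $v$.

*Proof.* For $\ell=0$ the set $\Lambda$ is empty. For $\ell\ge1$, call a child *heavy* if its subtree contains at least $(k+1)^{\ell-1}$ leaves of $\Lambda$. There are at most $k$ heavy children.

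Given $g_\omega$, the subtrees are labelled independently, each with a law depending only on its root label. By induction, the labels on $\Lambda$ in the other subtrees have a law that does not depend on $g_\omega$. So it suffices to show that the joint law of the heavy children's labels does not depend on $v$.

By (C2), there is $g^*$ with $\langle a_0,g^*\rangle=1$ and $\langle a_i,g^*\rangle=0$ for all heavy $i$. Translation by $(v'-v)g^*$ maps the law of $g_\omega$ given $v$ to its law given $v'$, and preserves the heavy labels. ∎

Now take an algorithm making fewer than $(k+1)^T$ calls. Each call reveals at most one leaf label. Fix the algorithm's random bits and the random indices drawn by the oracle. The algorithm becomes a decision tree on leaf labels. Reaching any given terminal node is the event that a fixed set of fewer than $(k+1)^T$ leaves has prescribed labels. By the claim, the output is independent of $S(\emptyset)$.

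A point $x_0\in\mathcal P$ satisfies (11) for at most three values of $S(\emptyset)$. The success probability, averaged over labellings, is therefore at most $3/q<2/3$. So the algorithm fails its guarantee on some labelling, and

$$
N(d,T)\ge(k+1)^T\ge\Big(\frac d{2^{19}T^3}\Big)^T.\qquad∎
$$

**Remark.** The polytope $\mathcal P$ may have many facets, which is irrelevant to sample complexity. For fixed $k$, however, it has at most $q^{3k}=\operatorname{poly}(T)$ vertices, and the weights $\mu_g$ can be used as variables. Hence, for every constant $K$, there are programs of size polynomial in $T$ that require $K^T$ samples.
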